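\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\calclayout

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\m}{\mathbf m}
\newcommand{\s}{\mathbf s}
\newcommand{\um}{\underline{\mathbf m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
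\newtheorem{hypo}[thm]{Hypothesis}

\title[Kramers' turnover in arbitrary dimension]{Kramers' turnover in arbitrary dimension for a general confining potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Langevin dynamics at temperature $h$ in a confining Morse potential on $\R^d$, with a friction $\gamma$ that may vanish with $h$. We compute the leading term of all the small eigenvalues of its generator in the critical regime $\gamma\asymp h$, in every dimension and allowing critical values to coincide. The prefactors are not determined by the Hessians at the critical points. They are given by a Markov chain on the Hamiltonian orbits that join the saddle points. For a generic potential in dimension $d\geq2$ there is no such orbit, and the turnover known in dimension one does not occur at this scale. When a homoclinic orbit exists, the prefactor may oscillate periodically in $\log h$. We also obtain two-sided bounds for all smaller frictions.
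\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Consider a particle in a potential $W:\R^d\to\R$, coupled with friction $\gamma>0$ to a bath at temperature $h>0$. Its state $Z_t=(x_t,v_t)$ solves
\begin{equation}\label{sde}
\D x_t=v_t\,\D t,\qquad \D v_t=-\nabla W(x_t)\,\D t-\gamma v_t\,\D t+\sqrt{2\gamma h}\,\D B_t .
\end{equation}
If $W$ is a Morse function with $n_0$ local minima, the generator has $n_0$ exponentially small eigenvalues as $h\to0$. They are the rates at which the wells exchange mass, and the Eyring--Kramers law gives their sharp asymptotics.

For fixed $\gamma$ this law was proved in \cite{HHS08,HHS11} and extended in \cite{BLM,De}; mean transition times are treated in \cite{LRS}. It also holds for non local operators, such as the semiclassical random walk \cite{BHM} and linear Boltzmann operators \cite{No23}. The assumptions that separate the critical values were removed in \cite{Mi} for the Witten Laplacian, in \cite{BLM} for Fokker--Planck operators and in \cite{No24} for the random walk. In all these works the analysis of a transition takes place near the saddle points, and the leading prefactor depends on $W$ only through its Hessians at the critical points.

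Kramers \cite{Kr} already observed that this description breaks down at weak coupling. A particle that has just crossed a saddle loses an energy of order $\gamma$ during one excursion in the new well. If $\gamma\lesssim h$, it may come back and cross again. The resulting change of behaviour is called the \emph{turnover}. The scale $\gamma\asymp h$ is also natural for the walk of \cite{BHM,No24}: if its steps of size $h$ are applied to the velocity at unit rate, they produce a diffusion coefficient of order $h^2$, which is the value of $\gamma h$ when $\gamma\asymp h$.

In dimension one, a formula across the turnover was derived by Mel'nikov and Meshkov \cite{MM}, see also \cite{PGH}. The multidimensional problem is the relevant one for molecules, and the answer is expected to depend on the Hamiltonian dynamics. Landauer and Swanson \cite{LS} argued that the equilibrium rate of Eyring then remains valid down to very weak friction. Borkovec and Berne \cite{BB} found a reduction factor of order $\gamma h^{-d}$, instead of $\gamma/h$, when the modes are strongly coupled. An approximate turnover theory for several modes was proposed in \cite{HP}, and \cite{HTB} surveys the subject. These arguments are formal. Averaging theorems such as \cite{FW} let $\gamma\to0$ at fixed $h$. We know of no rigorous treatment of \eqref{sde} for $\gamma\asymp h$ and $d\geq2$.

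The aim of this work is to solve this case for general potentials, in the spirit of \cite{Mi,No24}. Since the answer is not local, we do not construct accurate quasimodes near the saddles. We apply a resolvent to crude quasimodes. This reduces the spectral problem to the fate of a \emph{typical} trajectory leaving a saddle, which we then follow.

Several ingredients come from elsewhere. The reduction is a spectral version of the reactive flux method \cite{Ch}, and it uses the hypocoercivity method of \cite{DMS} and the velocity reversal symmetry as in \cite{HHS11}. The Gaussian energy increments are those of \cite{MM}. The scattering matrix of an orbit homoclinic to a saddle-center, and the logarithmic twist of the return map, belong to Hamiltonian dynamics \cite{Le,MHO,GLT}. Noisy trajectories along chains of hyperbolic equilibria were studied in \cite{Ba}.

\subsection{Setting}

Let $H=|v|^2/2+W(x)$ and $\D\mu=\e^{-H/h}\D x\,\D v$. Norms and scalar products are those of $L^2(\mu)$. The generator of \eqref{sde} is $-P$, where
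$$P=X+\gamma\cO,\qquad X=-v\cdot\nabla_x+\nabla W\cdot\nabla_v,\qquad \cO=-h\Delta_v+v\cdot\nabla_v .$$
Here $X$ is skew-symmetric and $\cO\geq0$. The closure of $P$ from $C_c^\infty(\R^{2d})$, still denoted $P$, is maximal accretive \cite[Chapter 5]{HN}. We have $P^*=RPR$, where $Ru(x,v)=u(x,-v)$.

We call \emph{saddle} a critical point $\s$ of $W$ of index one. The eigenvalues of the Hessian $W''(\s)$ are denoted $-\nu_\s^2,\omega_{\s,2}^2,\dots,\omega_{\s,d}^2$, with $\nu_\s,\omega_{\s,j}>0$, and we set
\begin{equation}\label{bk}
b_\s=\prod_{j=2}^d\omega_{\s,j}^{-1},\qquad \kappa_\s(\gamma)=\frac{\sqrt{\gamma^2+4\nu_\s^2}-\gamma}{2\nu_\s}.
\end{equation}
A saddle is \emph{separating} if the two local components of $\{W<W(\s)\}$ near $\s$ lie in different global components. We denote by $\Sigma$ the set of values of $W$ at separating saddles, and by $\cS_\sigma$ the set of all saddles in $\{W=\sigma\}$.

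The unstable manifold of $(\s,0)$ for the Hamiltonian flow of $H$ is a curve. It consists of $(\s,0)$ and two trajectories, called the \emph{branches} of $\s$. A branch is a \emph{connection} if it converges as $t\to+\infty$ to $(\s',0)$ for some saddle $\s'$. It is \emph{homoclinic} if $\s'=\s$.

\begin{hypo}\label{hyp}
The potential $W$ is a smooth Morse function with bounded Hessian and $n_0\geq2$ local minima. It tends to $+\infty$ at infinity, and $|\nabla W|\geq1/C$ outside a compact set. For $\sigma\in\Sigma$, no branch of a saddle in $\cS_\sigma$ converges to a critical point of index at least $2$.
\end{hypo}

The last condition holds in particular if no critical point of index at least $2$ has its value in $\Sigma$. Any number of minima and saddles may lie at the same height. Hypothesis \ref{hyp} is assumed throughout, and $c,C$ denote positive constants independent of $h$ and $\gamma$.

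Our main result is Theorem \ref{main}. Its statement requires the objects of Sections \ref{seclab} and \ref{secscat}, so we first give a short version.

\begin{thm}\label{short}
For $h$ small and all $\gamma\in(0,1]$, the spectrum of $P$ in $\{\re\lambda\leq c\gamma\}$ consists of $n_0$ real eigenvalues $0=\lambda_1<\lambda_2\leq\dots\leq\lambda_{n_0}$. If $h\to0$ and $\gamma/h$ tends to a limit in $(0,+\infty]$, they are equivalent to the eigenvalues of an explicit symmetric matrix. When the limit is finite, this matrix is computed from a Markov chain on the connections. Apart from the Arrhenius factors, it depends on $h$ and $\gamma$ only through $\gamma/h$ and the phases $h^{i\omega_{\s,j}/\nu_\s}$.
\end{thm}

The consequences are easiest to read for a \emph{double well}. By this we mean that there are two minima $\m_1,\m_2$, and a single saddle $\s$ at the separating value. Define the transmission factor $\kappa(h,\gamma)$ by
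$$\lambda_2=\kappa(h,\gamma)\,\frac{b_\s}{2\pi}\sum_{i=1,2}\sqrt{\det W''(\m_i)}\;\e^{-(W(\s)-W(\m_i))/h}.$$
Eyring's formula corresponds to $\kappa=1$, and that of Kramers to $\kappa=\kappa_\s(\gamma)$.

\begin{thm}\label{double}
Let $W$ be a double well.
\begin{enumerate}[label=\alph*)]
\item Suppose that no branch of $\s$ is homoclinic, which is generic if $d\geq2$. Then for every $\delta>0$,
$$\kappa(h,\gamma)=\kappa_\s(\gamma)+o(1)\quad\text{as $h\to0$, uniformly for }\delta h\leq\gamma\leq1 .$$
Moreover $\kappa(h,\gamma)\,h/\gamma\to+\infty$ when $h\to0$ and $\gamma/h\to0$.
\item Suppose that a branch of $\s$ is homoclinic. Then for every $\delta>0$ there is a continuous function $\Theta_\delta$ from the torus $\mathbb T^{d-1}\subset\C^{d-1}$ to $(0,1)$ such that
$$\kappa(h,\delta h)=\Theta_\delta\big(h^{i\omega_{\s,2}/\nu_\s},\dots,h^{i\omega_{\s,d}/\nu_\s}\big)+o(1).$$
\item For every $\delta>0$ there is a double well in $\R^2$ for which $\Theta_\delta$ is not constant. Thus $\kappa(h,\delta h)$ may have no limit as $h\to0$.
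\item In all cases, for $h$ small and $0<\gamma\leq1$,
$$c\min(1,\gamma/h)\leq\kappa(h,\gamma)\leq C\min(1,\gamma/h^{d}).$$
\end{enumerate}
\end{thm}

So the turnover is visible at the scale $\gamma\asymp h$ if and only if the saddle has a homoclinic branch. This is always the case for $d=1$. It also happens when a symmetry confines a branch to a line. In the generic case, item a) confirms the prediction of \cite{LS} at this scale, and shows that the one-dimensional law $\kappa\asymp\gamma/h$ fails for every $\gamma\ll h$.

The lower bound in d) is attained in every dimension: add harmonic transverse modes to a one-dimensional double well, and apply d) with $d=1$. The upper bound has the order predicted in \cite{BB}. We do not obtain an equivalent for $\gamma\ll h$, where one would have to follow the Hamiltonian flow over times of order $h/\gamma$.

\section{Labeling of the minima}\label{seclab}

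We use the labeling of \cite{HKN,HHS11,Mi} in the following form. A \emph{well} of level $\sigma$ is a connected component of $\{W<\sigma\}$, and $\mathcal C_\sigma$ is the set of these wells. Near a saddle $\s\in\cS_\sigma$ we choose orthonormal coordinates $x=(x_1,x')$ centered at $\s$ such that
$$W=\sigma-\tfrac12\nu_\s^2x_1^2+\tfrac12\sum_{j\geq2}\omega_{\s,j}^2x_j^2+O(|x|^3).$$
Let $D_\s^\pm\in\mathcal C_\sigma$ be the well containing $(\pm t,0)$ for small $t>0$. The \emph{jump} at $\s$ of a function $\varphi:\mathcal C_\sigma\to\R$ is
$$[\varphi]_\s=\varphi(D_\s^+)-\varphi(D_\s^-).$$

Order the set $\mathcal U^{(0)}$ of local minima by non decreasing values of $W$, breaking ties arbitrarily. Let $\um$ be the first minimum, and $\m_D$ the first minimum in a well $D$. For $\m\neq\um$, let $\sigma(\m)$ be the largest $\sigma$ such that $\m=\m_D$ for some $D\in\mathcal C_\sigma$, and let $D(\m)$ be this well. By Morse theory, $\sigma(\m)\in\Sigma$. We set $D(\um)=\R^d$ and
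$$M_\m=\big(\det W''(\m)\big)^{-1/2}\e^{-W(\m)/h}.$$
A function $\varphi$ on $\mathcal U^{(0)}$ defines a function on each $\mathcal C_\sigma$ by $\varphi^\sigma(D)=\varphi(\m_D)$. To $a\in\R^{\mathcal U^{(0)}}$ we associate
$$\varphi_a=\sum_\m a_\m\1_{D(\m)},\qquad a^\sigma=\sum_{\sigma(\m)=\sigma}a_\m\1_{D(\m)},\qquad |a|_h^2=\sum_{\m\neq\um}a_\m^2\,\e^{-\sigma(\m)/h}.$$
We regard $\varphi_a$ as a function on $\mathcal U^{(0)}$, and $a^\sigma$ as a function on $\mathcal C_\sigma$.

\begin{lem}\label{label}
Uniformly in $h$, we have $\sum M_\m\varphi_a(\m)^2\asymp\sum M_\m a_\m^2$. For $\sigma\in\Sigma$, the functions $\varphi_a^\sigma$ and $a^\sigma$ have the same jumps, and
$$\sum_{\s\in\cS_\sigma}[a^\sigma]_\s^2\asymp\sum_{\sigma(\m)=\sigma}a_\m^2 .$$
\end{lem}

\begin{proof}
The minimum $\m$ is the first one in $D(\m)$. Hence the matrix $\1_{D(\m)}(\m')(M_{\m'}/M_\m)^{1/2}$ is triangular, with unit diagonal and bounded entries. This gives the first claim.

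If $\m=\um$ or $\sigma(\m)>\sigma$, then $\1_{D(\m)}$ is constant on each component of $\{W\leq\sigma\}$, so it has no jump. If $\sigma(\m)<\sigma$, then $D(\m)$ contains no $\m_D$ with $D\in\mathcal C_\sigma$. Thus $\varphi_a^\sigma$ and $a^\sigma$ have the same jumps. Finally, the wells in one component of $\{W\leq\sigma\}$ are linked by saddles of $\cS_\sigma$, and $a^\sigma$ vanishes on the well containing the first minimum of this component. So the jumps determine $a^\sigma$.
\end{proof}

\begin{defi}\label{network}
A family $\cQ=(\cQ_\sigma)_{\sigma\in\Sigma}$ of quadratic forms on the spaces $\R^{\mathcal C_\sigma}$ is \emph{admissible} if $\cQ_\sigma(\varphi)\asymp\sum_{\s\in\cS_\sigma}[\varphi]_\s^2$. We then denote by $0=\Lambda_1(\cQ)<\Lambda_2(\cQ)\leq\dots\leq\Lambda_{n_0}(\cQ)$ the min-max values on $\R^{\mathcal U^{(0)}}$ of
$$\varphi\longmapsto\frac1{2\pi}\,\frac{\sum_{\sigma\in\Sigma}\e^{-\sigma/h}\,\cQ_\sigma(\varphi^\sigma)}{\sum_\m M_\m\,\varphi(\m)^2}.$$
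\end{defi}

An admissible form depends only on the jumps of its argument. The families of Eyring and of Kramers are
$$\cQ^{\mathrm E}_\sigma(\varphi)=\sum_{\s\in\cS_\sigma}b_\s[\varphi]_\s^2,\qquad \cQ^{\mathrm K,\gamma}_\sigma(\varphi)=\sum_{\s\in\cS_\sigma}b_\s\kappa_\s(\gamma)[\varphi]_\s^2 .$$
We now construct the family that replaces them when $\gamma\asymp h$.

\section{Scattering along the connections}\label{secscat}

Fix $\sigma\in\Sigma$. We often drop the index $\s$, and put primes on the quantities attached to $\s'$. Near $(\s,0)$ we use the linear coordinates
\begin{equation}\label{coord}
p=\frac{v_1+\nu x_1}{\sqrt2},\qquad q=\frac{v_1-\nu x_1}{\sqrt2},\qquad \zeta_j=\frac{\omega_jx_j+iv_j}{\sqrt2}\quad(2\leq j\leq d).
\end{equation}
The quadratic part of $H-\sigma$ is $pq+|\zeta|^2$. The linearized flow is $\dot p=\nu p$, $\dot q=-\nu q$, $\dot\zeta=-i\omega\zeta$. Products and powers involving $\omega$ are taken componentwise.

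We parametrize the branches $\Gamma_\s^\pm$ so that $p\sim\pm\e^{\nu t}$ as $t\to-\infty$. The \emph{action} of a branch $\Gamma=(x_\Gamma,v_\Gamma)$ is $A_\Gamma=\int_\R|v_\Gamma|^2\D t$.

\begin{lem}\label{branch}
Let $\Gamma=\Gamma_\s^\varsigma$, with $\s\in\cS_\sigma$ and $\varsigma=\pm$.
\begin{enumerate}[label=\alph*)]
\item The curve $x_\Gamma$ stays in the closure of $D_\s^\varsigma$, and $A_\Gamma<\infty$ if and only if $\Gamma$ is a connection. In this case $\Gamma$ is the time reversal of a branch $\Gamma_{\s'}^{\varsigma'}$, we have $D_{\s'}^{\varsigma'}=D_\s^\varsigma$, and $q'\sim-\varsigma'\e^{-\nu'(t-t_\Gamma)}$ as $t\to+\infty$ for some $t_\Gamma\in\R$. We say that $\Gamma$ arrives at $(\s',\varsigma')$.
\item Let $\Gamma$ be a connection, and let $\mathcal Y$ be the space of solutions $Y$ of the linearized flow along $\Gamma$ such that $\D H(Y)=0$. For $Y\in\mathcal Y$ there are $z,z'\in\C^{d-1}$ such that, in the coordinates \eqref{coord} at $\s$ and at $\s'$,
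$$Y(t)=(0,0,\e^{-i\omega t}z)+o(1)\ \text{ at }-\infty,\qquad Y(t)=(0,0,\e^{-i\omega'(t-t_\Gamma)}z')+o(1)\ \text{ at }+\infty .$$
The relation $z'=S_\Gamma z$ defines an $\R$-linear automorphism of $\C^{d-1}$, which sends the measure $b_\s\D z$ to $b_{\s'}\D z'$.
\end{enumerate}
\end{lem}

\begin{proof}
The curve $x_\Gamma$ stays in $\{W\leq\sigma\}$ and meets no critical point of level $\sigma$. A regular point of $\{W=\sigma\}$ adheres to only one well, whence the first claim.

Suppose that $A_\Gamma<\infty$. The derivatives of $v_\Gamma$ are bounded, so $v_\Gamma$ and $\dot v_\Gamma$ tend to $0$, and $x_\Gamma$ converges to a critical point of level $\sigma$. It cannot be a minimum, so it is a saddle $\s'$ by Hypothesis \ref{hyp}. On the center manifold of $(\s',0)$, the function $H-\sigma$ is positive definite. Hence a trajectory of energy $\sigma$ converging to $(\s',0)$ lies on the stable manifold, which is the time reversal of the unstable one. This proves a).

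The coefficients of the linearized equation converge exponentially fast at $-\infty$ to a diagonalizable matrix. By Levinson's theorem \cite[Chapter 3]{CL}, there is a basis of solutions asymptotic to the exponential solutions of the limit equation. One of them is proportional to $\dot\Gamma$, one grows like $\e^{-\nu t}$, and the others oscillate. The quantity $\D H(Y)$ is constant in time, and $\D H(\Gamma(t))\to0$. So $\mathcal Y$ is the hyperplane of solutions that are bounded at $-\infty$, and $Y\mapsto z$ identifies $\mathcal Y/\R\dot\Gamma$ with $\C^{d-1}$. The same holds at $+\infty$. Finally, $S_\Gamma$ preserves the symplectic form, and the Liouville measure in the variables $\zeta$ is $2^{d-1}b_\s\D\zeta$.
\end{proof}

\begin{defi}\label{chain}
Let $\delta>0$ and $\theta=(\theta_\s)_\s$, with $\theta_\s\in\mathbb T^{d-1}$. The \emph{scattering chain} has states $(\s,\varsigma,z,E)\in\cS_\sigma\times\{\pm\}\times\C^{d-1}\times\R$. The well of such a state is $D_\s^\varsigma$. If $\Gamma=\Gamma_\s^\varsigma$ is not a connection, the chain stops. If $\Gamma$ arrives at $(\s',\varsigma')$, draw an independent standard Gaussian variable $\mathfrak g$ and set
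\begin{equation}\label{step}
z'=S_\Gamma z,\qquad E'=E-\delta A_\Gamma+\sqrt{2\delta A_\Gamma}\,\mathfrak g,\qquad e=E'-|z'|^2 .
\end{equation}
The next state is
$$\big(\s',\ -\varsigma'\sgn e,\ \theta_{\s'}|e|^{i\omega'/\nu'}z',\ E'\big).$$
The step is called a \emph{crossing} if $e>0$. Under $\PP_{\s,\pm}$ the chain starts from $(\s,\pm,z,E)$, where $(z,E)$ has density $\pi^{1-d}\e^{-E}\1_{E>|z|^2}$.
\end{defi}

Here $hE$ stands for the energy above the barrier, $\sqrt h\,z$ for the amplitude of the transverse oscillations, and $he$ for the energy of the unstable mode. Under $\PP_{\s,\pm}$, the variable $z$ is a standard complex Gaussian vector and $E-|z|^2$ is an independent exponential variable.

From \eqref{step} we get $\E(\e^{E'/2}\mid E)=\e^{E/2-\delta A_\Gamma/4}$. Therefore
\begin{equation}\label{drift}
\PP\big(\text{the chain makes $n$ steps and }E_n\geq-K\ \big|\ E_0\big)\leq\e^{(E_0+K)/2-c\delta n}.
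\end{equation}
A crossing requires a positive energy, and the well changes only at crossings. So the well is eventually constant, and we denote its final value by $D_\infty$. We set
\begin{equation}\label{Qdelta}
\cQ_\sigma^{\delta,\theta}(\varphi)=\sum_{\s\in\cS_\sigma}b_\s[\varphi]_\s\Big(\E_{\s,+}\varphi(D_\infty)-\E_{\s,-}\varphi(D_\infty)\Big).
\end{equation}

\begin{prop}\label{positive}
The family $\cQ^{\delta,\theta}$ depends continuously on $(\delta,\theta)$. It is admissible, uniformly for $\delta$ in compact subsets of $(0,\infty)$. If there is no connection, it equals $\cQ^{\mathrm E}$.
\end{prop}

\begin{proof}
The last claim is clear. Since $e\neq0$ almost surely at each step, the first $n$ steps are almost surely continuous at any given value of the parameters. By \eqref{drift}, later crossings have a uniformly small probability. This proves continuity. The same argument gives joint continuity in the matrices $S_\Gamma$ and in the exponents $\omega/\nu\in[0,\infty)^{d-1}$, regarded as free parameters.

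Consider the measure $\mathfrak m=b_\s\pi^{1-d}\e^{-E}\D z\,\D E$ on the state space. The map $S_\Gamma$ transports $b_\s\D z$ to $b_{\s'}\D z'$. The Gaussian kernel in \eqref{step} preserves $\e^{-E}\D E$, because $\E\,\e^{E'-E}=1$. Distinct connections arrive at distinct pairs $(\s',\varsigma')$. The last part of a step is injective and preserves $\mathfrak m$, since it rotates each $z'_j$ by an angle that depends only on $|z'|$ and $E'$. Hence $\mathfrak m$ is sub-invariant.

A step is a crossing exactly when it ends in $\mathcal X=\{E>|z|^2\}$. Let $\cK$ be the sub-Markov kernel of the first return to $\mathcal X$. The restriction of $\mathfrak m$ to $\mathcal X$ is sub-invariant for $\cK$. On the component $(\s,\pm)$, it is $b_\s$ times the initial law of $\PP_{\s,\pm}$.

Let $g=\pm[\varphi]_\s$ on this component, and $u=\sum_{n\geq0}\cK^ng$. By \eqref{drift} we have $|u|\leq C(1+E)$, so $u\in L^2(\mathcal X,\mathfrak m)$. Starting from a point of the component $(\s,\pm)$, the expectation of $\varphi(D_\infty)$ is $\varphi(D_\s^\pm)+u-g$. With the norms of $L^2(\mathcal X,\mathfrak m)$, we have $\|g\|^2=2\sum b_\s[\varphi]_\s^2$ and $g=u-\cK u$. Hence
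$$\cQ_\sigma^{\delta,\theta}(\varphi)=\langle g,u\rangle-\tfrac12\|g\|^2=\tfrac12\big(\|u\|^2-\|\cK u\|^2\big)\geq\tfrac12\int_{\mathcal X}(1-\cK1)\,\cK(u^2)\,\D\mathfrak m .$$
The last step uses $(\cK u)^2\leq\cK1\cdot\cK(u^2)$ and sub-invariance.

We have $\cK1<1$ everywhere: either the chain stops, or its energy can become very negative in one step, and \eqref{drift} applies. So if the form vanishes, then $\cK u=0$, hence $u=0$ and $g=0$. The form is thus a positive definite function of the jumps. Uniformity follows by continuity and compactness.
\end{proof}

\begin{rema}
If $|S_\Gamma z|=|z|$ for all connections, and in particular if $d=1$, then $E-|z|^2$ performs a Gaussian random walk and $\theta$ plays no role. This is the walk whose Wiener--Hopf analysis gives the formula of \cite{MM}. In general $S_\Gamma$ exchanges energy between the unstable mode and the transverse ones.
\end{rema}

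\section{Rough localization of the spectrum}

\begin{prop}\label{rough}
For $h$ small and all $\gamma\in(0,1]$, the spectrum of $P$ in $\{\re\lambda\leq c\gamma\}$ consists of $n_0$ eigenvalues, counted with algebraic multiplicity. They are real, non negative and $O(\gamma\e^{-c/h})$. The associated spectral projector $\Pi_0$ is uniformly bounded, and satisfies $\Pi_0^*R=R\Pi_0$ and
\begin{equation}\label{proj}
\|(1-\Pi_0)u\|\leq C\gamma^{-1}\|Pu\|,\qquad u\in D(P).
\end{equation}
The form $\langle u,Rw\rangle$ is a scalar product on $\Ran\Pi_0$, for which $P$ is self-adjoint.
\end{prop}

\begin{proof}
We follow \cite{DMS}, keeping track of $\gamma$. Let $\Pi$ be the average in $v$ against the Maxwellian. Then $\cO\geq1-\Pi$, $\Pi X\Pi=0$ and $(X\Pi)^*X\Pi=\cW\Pi$, with $\cW=-h\Delta+\nabla W\cdot\nabla$. The operator $h\cW$ is unitarily equivalent to a Witten Laplacian. So $\cW$ has $n_0$ eigenvalues of size $O(\e^{-c/h})$, and the rest of its spectrum lies in $[c,\infty)$, see \cite{HKN}. Let $\Pi_\cW$ be the orthogonal projector on the corresponding $n_0$ eigenfunctions.

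Set $\mathsf A=(1+\cW)^{-1}(X\Pi)^*$. Then $\mathsf A=\Pi\mathsf A(1-\Pi)$, $\mathsf A\cO=\mathsf A$, $\|\mathsf A\|\leq1/2$ and $\|X\mathsf A\|\leq1$. If $w$ depends only on $x$, then $(1-\Pi)X^2w=v\cdot w''v-h\Delta w$. Bochner's formula and the bound on $W''$ give
$$\|(1-\Pi)X^2w\|^2=2h^2\|w''\|^2\leq2\|\cW w\|^2+C\langle\cW w,w\rangle .$$
By duality, $\|\mathsf AX(1-\Pi)\|\leq C$. Let $\mathsf M=1+\eta\gamma(\mathsf A+\mathsf A^*)$ with $\eta>0$ small. For $u\in C_c^\infty$, hence for $u\in D(P)$,
\begin{align*}
\gamma^{-1}\re\langle Pu,\mathsf Mu\rangle&\geq(1-\eta)\|(1-\Pi)u\|^2+\eta\big\langle\cW(1+\cW)^{-1}\Pi u,\Pi u\big\rangle-C\eta\|(1-\Pi)u\|\,\|u\|\\
&\geq c\|u\|^2-C\|\Pi_\cW u\|^2 .
\end{align*}

For each minimum $\m$, let $\psi_\m$ be a normalized cut-off function of $H$, supported near $(\m,0)$ and constant in a smaller neighborhood. Let $\Pi_V$ be the orthogonal projector on $V=\operatorname{span}(\psi_\m)$. Since $X\psi_\m=0$, both $P\psi_\m$ and $P^*\psi_\m$ are $O(\gamma\e^{-c/h})$. Each $\psi_\m$ is exponentially close to a normalized cut-off function of $x$, so $\Pi_V-\Pi_\cW=O(\e^{-c/h})$. We deduce that, for some $c_1>0$,
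$$\|(P-\lambda)u\|\geq c\gamma\|u\|\qquad\text{if }u\in D(P)\cap V^\perp\text{ and }\re\lambda\leq2c_1\gamma .$$

The operator $P_0=(1-\Pi_V)P(1-\Pi_V)$ differs from $P$ by a bounded operator of norm $O(\gamma\e^{-c/h})$. On $V^\perp$ it satisfies the same lower bound, and $P_0-\lambda$ is invertible for very negative $\lambda$. So it is invertible on $V^\perp$ in the whole half-plane. On $V$ it vanishes. A Neumann series now gives $(P-\lambda)^{-1}=O(\gamma^{-1})$ for $\re\lambda\leq2c_1\gamma$ and $|\lambda|\geq c_1\gamma$, as well as $\Pi_0=\Pi_V+O(\e^{-c/h})$. This yields the number of eigenvalues and their size. The bound \eqref{proj} follows from
$$(1-\Pi_0)u=-\frac1{2i\pi}\oint_{|\lambda|=c_1\gamma}\lambda^{-1}(\lambda-P)^{-1}Pu\,\D\lambda .$$
The remaining claims follow from $P^*R=RP$, from $R=1$ on $V$, and from accretivity.
\end{proof}

\section{Quasimodes}

Fix $\sigma\in\Sigma$. Choose $r_0>0$ small, then $r_1\ll r_0^2$ such that $W$ has no critical value in $(\sigma,\sigma+3r_1]$. Remove from $\{W<\sigma+3r_1\}$ the discs $\{x_1=0,\ |x'|\leq r_0\}$ attached to the saddles of $\cS_\sigma$. By Morse theory, each component of the remaining set contains at most one well of level $\sigma$.

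Given $\varphi:\mathcal C_\sigma\to\R$, consider the function equal to $\varphi(D)$ on the component containing $D$, and to $0$ on the components containing no well. In each strip $\{|x_1|\leq h,\ |x'|\leq r_0\}$, replace it by
$$\tfrac12\big(\varphi(D_\s^+)+\varphi(D_\s^-)\big)+[\varphi]_\s\,\vartheta(x_1/h),$$
where $\vartheta$ is smooth, non decreasing and equal to $\pm1/2$ for $\pm t\geq1$. Finally multiply by $\chi(W)$, where $\chi$ is a cut-off function equal to $1$ below $\sigma+r_1$ and to $0$ above $\sigma+2r_1$.

This defines $f_\varphi\in C_c^\infty(\R^d)$, depending linearly on $\varphi$. Its gradient is supported in the strips and in $\{W\geq\sigma+r_1\}$. In the strips we have
\begin{equation}\label{strip}
W-\sigma\geq c|x'|^2-Ch^2 .
\end{equation}
For $\m\neq\um$, let $f_\m$ be the function obtained with $\sigma=\sigma(\m)$ and $\varphi=\1_{D(\m)}$. We set $f_{\um}=1$ and
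$$f_a=\sum_\m a_\m f_\m=a_{\um}+\sum_{\sigma\in\Sigma}f_{a^\sigma}.$$

We also need functions of the energy. For $\m\neq\um$ let
$$g_\m=\1_{D(\m)}(x)\,\chi_0\big((H-\sigma(\m))/h\big),$$
where $\chi_0$ is a cut-off function equal to $1$ below $-2$ and to $0$ above $-1$. Then $g_\m$ is smooth and $Xg_\m=0$.

\begin{lem}\label{quasi}
Uniformly in $\gamma\in(0,1]$,
\begin{gather}
\|f_a\|^2=(1+o(1))(2\pi h)^d\sum_\m M_\m\varphi_a(\m)^2,\qquad \|(1-\Pi_0)f_a\|\leq Ch^{-1}|a|_h,\label{gram}\\
\|f_\m-g_\m\|^2+\langle\cO g_\m,g_\m\rangle\leq C\e^{-\sigma(\m)/h}.\label{fg}
\end{gather}
\end{lem}

\begin{proof}
On a small ball around any minimum $\m'$, the function $f_\m$ equals $\1_{D(\m)}(\m')$. Outside these balls, $W\geq W(\m)+c$ on its support. The first estimate then follows from Laplace's method and Lemma \ref{label}.

Write $\sigma=\sigma(\m)$. By \eqref{strip}, $f_\m=g_\m$ on $\{H\leq\sigma-2h\}$. The complement of this set has $\mu$-measure $O(\e^{-\sigma/h})$, which gives the bound on $f_\m-g_\m$. Since $|\cO g_\m|\leq C/h$, we also get $\|Pg_\m\|\leq C\gamma h^{-1}\e^{-\sigma/2h}$. The second estimate in \eqref{gram} now follows from \eqref{proj}. Finally,
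$$\langle\cO g_\m,g_\m\rangle=h\|\nabla_vg_\m\|^2\leq Ch^{-1}\e^{-\sigma/h}\int_{\sigma-2h\leq H\leq\sigma}|v|^2\,\D x\,\D v .$$
The last integral is $O(h)$, because $\int_{H\leq E}|v|^2\D x\,\D v=C_d\int(E-W)_+^{1+d/2}\D x$ is a $C^1$ function of $E$.
\end{proof}

\section{Trajectories starting from a saddle}

From now on we set
$$\varepsilon=h^{d+3}\gamma,$$
and $\tau$ is an exponential time of parameter $\varepsilon$, independent of the process. Fix $\sigma\in\Sigma$, $\s\in\cS_\sigma$ and $\varphi:\mathcal C_\sigma\to\R$. Consider on the strip of $\s$ the measure
$$(\pm v_1)_+\,h^{-1}\vartheta'(x_1/h)\,\chi(W)\,\D\mu .$$
By Laplace's method, its mass is
\begin{equation}\label{mass}
(1+o(1))\,(2\pi h)^d\,\frac{b_\s}{2\pi}\,\e^{-\sigma/h}.
\end{equation}
We normalize it, and denote by $\E^h_{\s,\pm}$ the expectation for the process \eqref{sde} with this initial law. At time $0$ we have $|x_1|\leq h$. The pair $(v_1^2/2h,\ \zeta/\sqrt h)$ converges in law to an exponential variable and an independent standard complex Gaussian vector.

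The goal of this section is to compute the limit of $\E^h_{\s,\pm}f_\varphi(x_\tau)$ when $\gamma/h$ is bounded from below. For random quantities, the symbols $O$ and $o$ are understood in probability.

\subsection{Trapping below the barrier}

Let $U=H+\alpha\gamma\,v\cdot\nabla W$, with $\alpha>0$ small and fixed. A direct computation gives
$$-PU=\gamma\big(hd-|v|^2+\alpha\,v\cdot W''v-\alpha|\nabla W|^2-\alpha\gamma\,v\cdot\nabla W\big).$$
Since $\nabla_vU=v+\alpha\gamma\nabla W$, we obtain for $\alpha$ small
\begin{equation}\label{lyap}
-PU+\frac\gamma4|\nabla_vU|^2\leq\gamma\Big(hd-c\big(|v|^2+|\nabla W|^2\big)\Big).
\end{equation}

\begin{lem}\label{trap}
Suppose that $\gamma/h$ is bounded from below. Let $T=O(|\log h|)$ be a stopping time. For $K$ large and fixed,
$$\PP\big(U(Z_T)\leq\sigma-Kh\ \text{ and }\ f_\varphi(x_\tau)\neq f_\varphi(x_T)\big)\leq C\e^{-K/4}+o(1).$$
\end{lem}

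\begin{proof}
We have $U\geq W-\alpha^2|\nabla W|^2/2$. As $W''$ is bounded, $|\nabla W|^2\leq C(W-\min W)$. So for $\alpha$ small, the set $\{U\leq\sigma-h\}$ is bounded and contained in $\{W<\sigma+r_1\}$. By \eqref{strip}, it does not meet the strips. Hence $f_\varphi(x_t)$ is constant as long as $U(Z_t)\leq\sigma-h$.

Let $\Phi=\e^{(U-\sigma)/4h}$. By \eqref{lyap},
$$-P\Phi\leq\frac{\gamma\Phi}{4h}\Big(hd-c\big(|v|^2+|\nabla W|^2\big)\Big).$$
Take $r_2>0$ such that $W$ has no critical value in $[\sigma-2r_2,\sigma)$, and $K_0\geq1$. The set $\{\sigma-r_2\leq U\leq\sigma-K_0h\}$ is at distance at least $c\sqrt{K_0h}$ from the critical points of $H$. So $-P\Phi\leq0$ on this set if $K_0$ is large. On $\{U\leq\sigma-r_2\}$ we have $-P\Phi\leq C\e^{-r_2/4h}$.

By It\^o's formula, a trajectory starting in $\{U\leq\sigma-Kh\}$ reaches $\{U=\sigma-K_0h\}$ before time $t$ with probability at most
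$$\e^{K_0/4}\big(\e^{-K/4}+Ct\,\e^{-r_2/4h}\big).$$
We conclude by the strong Markov property, since $T\leq\tau\leq h^{-d-5}$ with probability $1-o(1)$.
\end{proof}

\subsection{Friction large compared with the temperature}

\begin{prop}\label{large}
If $h\to0$, $\gamma/h\to\infty$ and $\gamma\leq1$, then
$$\E^h_{\s,+}f_\varphi(x_\tau)-\E^h_{\s,-}f_\varphi(x_\tau)=\kappa_\s(\gamma)[\varphi]_\s+o(1).$$
\end{prop}

\begin{proof}
Let $y=Z-(\s,0)$, and let $y^0$ solve the linearization of \eqref{sde} at $(\s,0)$ with the same initial point and noise. The linear drift has the unstable eigenvalue $\tilde\nu=\nu\kappa_\s(\gamma)$, which satisfies $\tilde\nu(\tilde\nu+\gamma)=\nu^2$. The associated left eigenvector is $\ell=v_1+\nu^2x_1/\tilde\nu$. Let $y_u$ be the right eigenvector with $\ell(y_u)=1$; its $x_1$ component is positive. On $\ker\ell$, the linear flow is bounded uniformly in $t\geq0$ and $\gamma$. Therefore
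$$y^0_t=\sqrt h\,\e^{\tilde\nu t}\big(\xi y_u+\varrho_t\big),\qquad \xi=\frac{\ell(y_0)}{\sqrt h}+\sqrt{2\gamma}\int_0^\infty\e^{-\tilde\nu t}\D B^1_t,$$
where $\sup_t|\varrho_t|=O(1)$ and $\sup_{t\geq t_0}|\varrho_t|=o(1)$ as $t_0\to\infty$, uniformly in $h$ and $\gamma$.

Set $\rho=(h/\gamma)^{1/4}$, which tends to $0$, and define $T$ by $\sqrt h\,\e^{\tilde\nu T}=\rho$. Then $T\to\infty$ and $T=O(|\log h|)$. As long as $|y_t|\leq K\sqrt h\,\e^{\tilde\nu t}$, Duhamel's formula gives $|y_t-y^0_t|\leq CK^2h\,\e^{2\tilde\nu t}$. By a bootstrap argument, $y_t-y_t^0=o(\sqrt h\,\e^{\tilde\nu t})$ uniformly on $[0,T]$. In particular $y_T=\rho(\xi y_u+o(1))$.

It\^o's formula and \eqref{lyap} then yield
$$U(Z_T)-\sigma\leq O(h)+\gamma hdT-c\gamma\rho^2\big(\xi^2+o(1)\big)+O\big(\rho\sqrt{\gamma h}\big).$$
We have $\gamma\rho^2=\sqrt{\gamma h}\gg h$, and $1/\xi=O(1)$. So $(U(Z_T)-\sigma)/h\to-\infty$ in probability. By Lemma \ref{trap}, $f_\varphi(x_\tau)=\varphi(D_\s^{\sgn\xi})$ with probability $1-o(1)$.

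It remains to note that, for a standard Gaussian variable $\mathfrak g$,
$$\pm\E^h_{\s,\pm}\sgn\xi+o(1)=\int_0^\infty u\,\e^{-u^2/2}\,\E\sgn\big(u+\sqrt{\gamma/\tilde\nu}\,\mathfrak g\big)\D u=(1+\gamma/\tilde\nu)^{-1/2}=\kappa_\s(\gamma).\qedhere$$
\end{proof}

\subsection{Friction of the order of the temperature}

In this subsection $\delta=\gamma/h$ stays in a compact subset of $(0,\infty)$. We set
\begin{equation}\label{phase}
\theta(h)=\big(h^{i\omega_\s/\nu_\s}\big)_\s .
\end{equation}
We cut the trajectory at the distance $r=h^\beta$ from the saddles. The exponent $\beta>0$ is small and will be fixed in the proof of Lemma \ref{global}. Let $N$ be an integer with $\beta(N-1)\geq3$.

Near each saddle we put $H$ in Birkhoff normal form up to order $N$, see for instance \cite{MO}. That is, after a symplectic change of variables tangent to the identity, the terms of degree less than $N$ Poisson commute with $pq+|\zeta|^2$. A monomial with this property contains $p$ and $q$ to the same power, whatever the resonances between the $\omega_j$. So in the new coordinates, which we still write $y=(p,q,\zeta)$,
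\begin{equation}\label{nf}
H=\sigma+I+|\zeta|^2+F(I,\zeta)+O(|y|^N),\qquad I=pq,
\end{equation}
where $F$ is a polynomial and $F=O(I^2+|I||\zeta|+|\zeta|^3)$. The $p$-axis is invariant for the truncated Hamiltonian. Hence $q,\zeta=O(|p|^{N-1})$ on the branches, and $p,\zeta=O(|q|^{N-1})$ on their time reversals.

Suppose that at some stopping time the process is near $\s$, with $\zeta=O(\sqrt h)$ and $E:=(H-\sigma)/h=O(1)$. We say that it is
\begin{itemize}
\item \emph{outgoing} with state $(\s,\varsigma,z,E)$ if $p=\varsigma r(1+o(1))$, $q=O(h^{1-\beta})$ and $z=r^{i\omega/\nu}\zeta/\sqrt h$;
\item \emph{incoming} with state $(\s,\varsigma,z,E)$ if $q=-\varsigma r(1+o(1))$, $p=o(r)$ and $z=r^{-i\omega/\nu}\zeta/\sqrt h$.
\end{itemize}
In both cases $f_\varphi(x)=\varphi(D_\s^\varsigma)$ with probability $1-o(1)$. We will use the energy balance
\begin{equation}\label{energy}
\D(H/h)=\delta\big(hd-|v|^2\big)\D t+\sqrt{2\delta}\;v\cdot\D B .
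\end{equation}

\begin{lem}\label{local}
Suppose that the process is incoming with state $(\s,\varsigma,z,E)$, and that $e=E-|z|^2$ satisfies $1/e=O(1)$. Then after a time $O(|\log h|)$ it is outgoing with state
$$\big(\s,\ -\varsigma\sgn e,\ (h|e|)^{i\omega/\nu}z+o(1),\ E+o(1)\big).$$
Under the initial law of $\E^h_{\s,\pm}$, the process is outgoing after a time $O(|\log h|)$, and its state converges in law to the initial state of $\PP_{\s,\pm}$.
\end{lem}

\begin{proof}
Restart time at $0$. In the first case, \eqref{nf} gives $p_0q_0=he+o(h)$, so $|p_0|\asymp h/r$. In the second case $p_0$ and $q_0$ both equal $v_1/\sqrt2+O(h)$, so $|p_0|\asymp\sqrt h$. In both cases let $T=\nu^{-1}\log(r/|p_0|)$, which is $O(|\log h|)$.

Stop the process when one of the bounds $|y|\leq2r$, $|I|\leq Kh$, $|\zeta|\leq K\sqrt h$ fails, where $K$ is large. Up to this time and for $t\leq T$, It\^o's formula and \eqref{nf} give
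$$\D p=\nu_tp\,\D t+\D n^1_t,\qquad \D q=-\nu_tq\,\D t+\D n^2_t,\qquad \D\zeta=-i\omega\zeta\,\D t+\D n_t^3,$$
with $\nu_t=\nu(1+\partial_IF)=\nu+O(\sqrt h)$. The processes $n^j$ start from $0$, and their drifts and diffusion coefficients are $O(h)$, because $\sqrt{\gamma h}=O(h)$. Thus $\sup_{t\leq T}|n^j_t|=O(h|\log h|)$.

We solve these linear equations and integrate by parts in the terms $\D n^j$. Since $|p_0|\gg h|\log h|$, we get
$$p_t=p_0\e^{\nu t}(1+o(1)),\qquad q_t=q_0\e^{-\nu t}(1+o(1))+O(h|\log h|),\qquad \zeta_t=\e^{-i\omega t}\zeta_0+O(h|\log h|^2).$$
In particular $I_t=I_0+o(h)$. So the process is not stopped before $T$, up to an event whose probability is small when $K$ is large. By \eqref{energy} and $|v|\leq Cr$, the variable $E$ changes by $o(1)$. At time $T$ the process is therefore outgoing on the side $\sgn p_0$, with amplitude
$$r^{i\omega/\nu}\e^{-i\omega T}\zeta_0/\sqrt h+o(1)=|p_0|^{i\omega/\nu}\zeta_0/\sqrt h+o(1).$$

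In the first case, $\sgn p_0=-\varsigma\sgn e$, $|p_0|=h|e|r^{-1}(1+o(1))$ and $\zeta_0=\sqrt h\,r^{i\omega/\nu}z$. This is the claim. In the second case, $E=v_1^2/2h+|\zeta_0|^2/h+o(1)$. The limit law of $\zeta_0/\sqrt h$ is invariant under rotations and independent of $v_1$, so the phase does not affect it.
\end{proof}

\begin{lem}\label{global}
Suppose that the process is outgoing with state $(\s,\varsigma,z,E)$, and let $\Gamma=\Gamma_\s^\varsigma$.
\begin{enumerate}[label=\alph*)]
\item If $\Gamma$ is a connection arriving at $(\s',\varsigma')$, then after a time $O(|\log h|)$ the process is incoming with state
$$\big(\s',\ \varsigma',\ S_\Gamma z+o(1),\ E-\delta A_\Gamma+\sqrt{2\delta A_\Gamma}\,\mathfrak g+o(1)\big),$$
where $\mathfrak g$ is a standard Gaussian variable independent of the past.
\item If $\Gamma$ is not a connection, let $K,\eta>0$. After a time $O(|\log h|)$ we have $H\leq\sigma-Kh$ and $f_\varphi(x)=\varphi(D_\s^\varsigma)$, with probability at least $1-\eta-o(1)$.
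\end{enumerate}
\end{lem}

\begin{proof}
Let $t_0=\nu^{-1}\log r+o(1)$ be the time at which $\Gamma$ has the same coordinate $p$ as the process. Shift the clock of the process so that the present time is $t_0$. Then
$$Z_{t_0}=\Gamma(t_0)+\sqrt h\,Y_0+O(h^{1-\beta}),$$
where $Y_0$ is the tangent vector at $\Gamma(t_0)$ with components $(0,0,r^{-i\omega/\nu}z)$ in the normal form coordinates. In case a), let $t_1=t_\Gamma-\nu'^{-1}\log r$. In case b), let $t_1$ be a large constant.

The Hamiltonian vector field is globally Lipschitz. So its linearized flow on $[t_0,t_1]$ has norm $O(h^{-C_0\beta})$, where $C_0$ depends only on $W$. Friction and noise add to the Hamiltonian equation a term whose time integral is $O(h|\log h|)$. Let $Y$ solve the linearized equation along $\Gamma$ with $Y(t_0)=Y_0$. Two applications of Gronwall's lemma give, uniformly on $[t_0,t_1]$,
\begin{equation}\label{lin}
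Z_t=\Gamma(t)+\sqrt h\,Y(t)+O(h^{1-C_1\beta}),\qquad Y(t)=O(h^{-C_0\beta}),\qquad C_1=3C_0+2 .
\end{equation}
We fix $\beta=1/(8C_1)$. The remainder is then $o(\sqrt h)$, we have $Z_t-\Gamma(t)=O(h^{3/8})=o(r)$, and $N>C_0+2$.

Insert this in \eqref{energy}. The variation of $H/h$ between $t_0$ and $t_1$ is
$$-\delta\int_{t_0}^{t_1}|v_\Gamma|^2\D t+\sqrt{2\delta}\int_{t_0}^{t_1}v_\Gamma\cdot\D B+o(1).$$
Given the past, the stochastic integral is a centered Gaussian variable of variance $\int_{t_0}^{t_1}|v_\Gamma|^2\D t$. This gives the energy in a). It also proves b) for $t_1$ large: indeed $A_\Gamma=\infty$, and $f_\varphi=\varphi(D_\s^\varsigma)$ on a neighborhood of $x_\Gamma(t_1)$ independent of $h$.

It remains to compute $Y(t_1)$ in case a). By \eqref{nf} we have $\D H(Y_0)=O(r^{N-1})$. Subtract from $Y$ a multiple of the solution that grows like $\e^{-\nu t}$ at $-\infty$, so as to obtain an element $Y^\flat$ of $\mathcal Y$. The correction is $O(r^{N-2})$ at time $t_0$, hence $O(r^{N-2-C_0})=o(1)$ at time $t_1$.

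Choose once and for all a linear map $w\mapsto Y_w\in\mathcal Y$ such that $Y_w$ has amplitude $w$ at $-\infty$, and write $Y^\flat=Y_w+k\dot\Gamma$. At time $t_0$, the vector $\dot\Gamma$ has size of order $r$, and its direction tends to that of the $p$-axis. Comparing with $Y_0$, we find $w=z+o(1)$ and $kr=o(1)$. Since $\dot\Gamma(t_1)=O(r)$, Lemma \ref{branch} gives
$$Y(t_1)=\big(0,0,r^{i\omega'/\nu'}S_\Gamma z\big)+o(1).$$
This also holds in the normal form coordinates at $\s'$, whose differential is $1+O(r)$. The coordinates $p'$ and $\zeta'$ of $\Gamma(t_1)$ are $O(h^3)$, and $q'=-\varsigma'r(1+o(1))$. So \eqref{lin} shows that the process is incoming with the announced state.
\end{proof}

\begin{prop}\label{critical}
Suppose that $h\to0$ along a sequence such that $\gamma/h\to\delta\in(0,\infty)$ and $\theta(h)\to\theta$. Then
$$\E^h_{\s,\pm}f_\varphi(x_\tau)\longrightarrow\E_{\s,\pm}\varphi(D_\infty),$$
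where the right-hand side refers to the scattering chain with parameters $(\delta,\theta)$.
\end{prop}

\begin{proof}
Apply Lemmas \ref{local} and \ref{global} alternately. At each arrival the limit law of $e$ has a density, because of the Gaussian increment. So $1/e=O(1)$, and the discontinuity at $e=0$ is not charged. By induction, for every $n$, the first $n$ outgoing states converge jointly in law to those of the scattering chain, stopped at the first branch that is not a connection.

Let $\eta>0$ and let $K$ be large. By \eqref{drift} there is $n$ such that, with probability at least $1-\eta$, either the chain stops before making $n$ steps, or $E_n<-K$ and there is no later crossing. In the first case we apply item b) of Lemma \ref{global}. In both cases we obtain a stopping time $T=O(|\log h|)$ at which $H\leq\sigma-Kh$, and the law of $f_\varphi(x_T)$ is that of $\varphi(D_\infty)$, up to errors $O(\eta)+o(1)$ in probability.

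Since $U-H=O(h)$ on bounded sets, Lemma \ref{trap} shows that the two expectations differ by $O(\eta+\e^{-K/4})+o(1)$. Let $\eta\to0$ and $K\to\infty$.
\end{proof}

\section{Interaction between two quasimodes}

Let $f,g\in L^2(\mu)$ be real and even in $v$. We set
$$\bar f=\varepsilon(\varepsilon+P)^{-1}f,\qquad \cJ_\gamma(f,g)=\langle P\bar f,g\rangle=\varepsilon\langle f-\bar f,g\rangle,\qquad \cJ_\gamma(f)=\cJ_\gamma(f,f).$$
For bounded $f$, the function $\bar f$ is the expectation of $f(Z_\tau)$ as a function of the starting point. The form $\cJ_\gamma$ is symmetric because $P^*=RPR$. It satisfies $0\leq\cJ_\gamma(f)\leq2\varepsilon\|f\|^2$, and constants belong to its kernel.

\begin{prop}\label{inter}
Suppose that $h\to0$, and that either $\gamma/h$ stays in a compact subset of $(0,\infty)$, or $\gamma/h\to\infty$ with $\gamma\leq1$. Let $\cQ=\cQ^{\gamma/h,\theta(h)}$ in the first case and $\cQ=\cQ^{\mathrm K,\gamma}$ in the second. Then, uniformly in $a$,
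$$\cJ_\gamma(f_a)=(1+o(1))\,\frac{(2\pi h)^d}{2\pi}\sum_{\sigma\in\Sigma}\e^{-\sigma/h}\cQ_\sigma(\varphi_a^\sigma)\asymp h^d|a|_h^2 .$$
\end{prop}

\begin{proof}
Let $\varphi$ be a function on $\mathcal C_\sigma$. Since $f_\varphi$ depends only on $x$, we have $P^*f_\varphi=v\cdot\nabla f_\varphi$. This gives the flux formula
$$\cJ_\gamma(f,f_\varphi)=\int\bar f\;v\cdot\nabla f_\varphi\,\D\mu .$$
The region $\{W\geq\sigma+r_1\}$ has an exponentially smaller contribution than the strips. By \eqref{mass}, for $f$ uniformly bounded,
\begin{equation}\label{flux}
\cJ_\gamma(f,f_\varphi)=\frac{(2\pi h)^d}{2\pi}\,\e^{-\sigma/h}\bigg(\sum_{\s\in\cS_\sigma}b_\s[\varphi]_\s\Big(\E^h_{\s,+}f(Z_\tau)-\E^h_{\s,-}f(Z_\tau)\Big)+o(1)\bigg).
\end{equation}

Take $f=f_\varphi$. By Propositions \ref{large} and \ref{critical}, the large bracket is $\cQ_\sigma(\varphi)+o(1)$. In the first regime we argue along subsequences and use the continuity in Proposition \ref{positive}. By polarization, the error is uniform for bounded $\varphi$.

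For $\sigma(\m)>\sigma(\m')$, we apply \eqref{flux} with the gradient on $f_\m$:
$$\cJ_\gamma(f_{\m'},f_\m)=O\big(h^d\e^{-\sigma(\m)/h}\big)=o\big(h^d\e^{-(\sigma(\m)+\sigma(\m'))/2h}\big).$$
Summing, we obtain
$$\cJ_\gamma(f_a)=\frac{(2\pi h)^d}{2\pi}\sum_\sigma\e^{-\sigma/h}\cQ_\sigma(a^\sigma)+o(h^d)|a|_h^2 .$$
We conclude with Lemma \ref{label} and the admissibility of $\cQ$.
\end{proof}

Smaller frictions are handled by comparison. The monotonicity below is an instance of the known fact that a stronger antisymmetric part decreases the quadratic form of a resolvent, see for instance the variational formulas in \cite{KLO}.

\begin{lem}\label{mono}
For fixed $h$ and $f$, the function $\gamma\mapsto\cJ_\gamma(f)/\gamma$ is non increasing. Moreover, for all $\gamma\in(0,1]$,
$$\cJ_\gamma(f_a)\leq C\min(h^d,\gamma)\,|a|_h^2 .$$
\end{lem}

\begin{proof}
Let $\cG=h^{d+3}+\cO$, $\|u\|_\cG^2=\langle\cG u,u\rangle$ and $u=(\cG+\gamma^{-1}X)^{-1}f$. Then
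$$\cJ_\gamma(f)/\gamma=h^{d+3}\|f\|^2-h^{2d+6}\langle f,u\rangle,\qquad \langle f,u\rangle=\|u\|_\cG^2 .$$
The even and odd parts of $u$ in $v$ satisfy
$$\cG u_++\gamma^{-1}Xu_-=f,\qquad \cG u_-+\gamma^{-1}Xu_+=0 .$$
Let $u'$ correspond to some $\gamma'\geq\gamma$. Then
$$\|u\|_\cG^2=\langle f,u_+\rangle=\langle\cG u'_+,u_+\rangle-\frac1{\gamma'}\langle u'_-,Xu_+\rangle=\langle\cG u'_+,u_+\rangle+\frac\gamma{\gamma'}\langle u'_-,\cG u_-\rangle\leq\|u'\|_\cG\|u\|_\cG .$$
To justify the computation, approximate $u$ and $u'$ by functions of $C_c^\infty$ in the respective graph norms, which control $\|\cdot\|_\cG$. This proves the monotonicity.

The bound by $Ch^d|a|_h^2$ follows from \eqref{flux}, which holds for every $\gamma$. For the other bound, let $g=g_\m$. Since $Xg=0$, we have $\cJ_\gamma(g)=\gamma\langle\bar g,\cO g\rangle$. On the other hand,
$$\cJ_\gamma(g)=\langle P\bar g,\bar g\rangle+\varepsilon\|g-\bar g\|^2\geq\gamma\langle\cO\bar g,\bar g\rangle .$$
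The Cauchy--Schwarz inequality gives $\cJ_\gamma(g)\leq\gamma\langle\cO g,g\rangle$. By \eqref{fg},
$$\cJ_\gamma(f_\m)\leq2\cJ_\gamma(g_\m)+4\varepsilon\|f_\m-g_\m\|^2\leq C\gamma\,\e^{-\sigma(\m)/h}.\qedhere$$
\end{proof}

\section{Computation of the small eigenvalues}

We can now state the complete version of Theorem \ref{short}. Recall Definition \ref{network} and the notations \eqref{Qdelta} and \eqref{phase}.

\begin{thm}\label{main}
Under Hypothesis \ref{hyp}, let $\lambda_1\leq\dots\leq\lambda_{n_0}$ be the eigenvalues given by Proposition \ref{rough}. Then $\lambda_1=0$, and the following holds for $2\leq k\leq n_0$ as $h\to0$.
\begin{enumerate}[label=\alph*)]
\item Uniformly for $\gamma/h$ in compact subsets of $(0,\infty)$,
$$\lambda_k=(1+o(1))\,\Lambda_k\big(\cQ^{\gamma/h,\theta(h)}\big).$$
\item If $\gamma/h\to\infty$ and $\gamma\leq1$, then $\lambda_k=(1+o(1))\,\Lambda_k(\cQ^{\mathrm K,\gamma})$.
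\item For every $\delta>0$, uniformly for $0<\gamma\leq\delta h$,
$$(1-o(1))\,\frac\gamma{\delta h}\,\Lambda_k\big(\cQ^{\delta,\theta(h)}\big)\leq\lambda_k\leq C\min\Big(1,\frac\gamma{h^d}\Big)\Lambda_k(\cQ^{\mathrm E}).$$
\end{enumerate}
If no saddle with value in $\Sigma$ has a connection, the formula in b) holds uniformly for $\delta h\leq\gamma\leq1$, for every $\delta>0$. In that case $\lambda_k\gg(\gamma/h)\Lambda_k(\cQ^{\mathrm E})$ whenever $\gamma/h\to0$.
\end{thm}

Item b) is known for fixed $\gamma$ \cite{HHS11,BLM}. We include it so that the whole range $\gamma\geq\delta h$ is covered.

\begin{proof}
Proposition \ref{inter} gives $\cJ_\gamma(f_a)\geq ch^d|a|_h^2$ for $h\leq\gamma\leq1$, by an argument along subsequences. With Lemma \ref{mono}, we get for all $\gamma\in(0,1]$
\begin{equation}\label{lower}
\cJ_\gamma(f_a)\geq c\min(1,\gamma/h)\,h^d|a|_h^2 .
\end{equation}

The operator $\mathsf K=\varepsilon P(\varepsilon+P)^{-1}$ has norm at most $2\varepsilon$ and commutes with $\Pi_0$. Since $\Pi_0^*R=R\Pi_0$, the ranges of $\Pi_0$ and $1-\Pi_0$ are orthogonal for the form $\langle u,Rw\rangle$. Using $Rf_a=f_a$ and \eqref{gram}, we find
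\begin{align*}
\langle\mathsf K\Pi_0f_a,R\Pi_0f_a\rangle&=\cJ_\gamma(f_a)+O(\varepsilon h^{-2})|a|_h^2=(1+o(1))\,\cJ_\gamma(f_a),\\
\langle\Pi_0f_a,R\Pi_0f_a\rangle&=\|f_a\|^2+O(h^{-2})|a|_h^2=(1+o(1))(2\pi h)^d\sum_\m M_\m\varphi_a(\m)^2 .
\end{align*}
In the first line we used \eqref{lower} and $\varepsilon h^{-2}=\gamma h^{d+1}$. In the second we used Lemma \ref{label} and $\e^{-\sigma(\m)/h}\leq\e^{-c/h}M_\m$.

In particular, the functions $\Pi_0f_\m$ form a basis of $\Ran\Pi_0$. On this space $\mathsf K$ is self-adjoint for $\langle u,Rw\rangle$. Its eigenvalues are $\varepsilon\lambda_k/(\varepsilon+\lambda_k)=(1+o(1))\lambda_k$, because $\lambda_k=O(\gamma\e^{-c/h})$. By the min-max principle, and uniformly in $\gamma\in(0,1]$, the eigenvalue $\lambda_k$ is $1+o(1)$ times the $k$-th min-max value of
$$a\longmapsto\frac{\cJ_\gamma(f_a)}{(2\pi h)^d\sum_\m M_\m\varphi_a(\m)^2}.$$

The map $a\mapsto\varphi_a$ is bijective, so a) and b) follow from Proposition \ref{inter}. Item c) follows from Lemma \ref{mono}, which gives $\cJ_\gamma\geq(\gamma/\delta h)\cJ_{\delta h}$ as well as the upper bound.

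If there is no connection, then $\cQ^{\delta,\theta}=\cQ^{\mathrm E}$. Since $\kappa_\s(\gamma)\to1$ as $\gamma\to0$, items a) and b) combine into a uniform statement. The last claim follows from c) by taking $\delta$ arbitrarily small.
\end{proof}

\section{Generic potentials and oscillating prefactors}

We finally prove Theorem \ref{double}. We begin with the genericity statement, for any number of wells.

\begin{prop}\label{generic}
Let $d\geq2$. Among the potentials satisfying Hypothesis \ref{hyp}, those for which no saddle with value in $\Sigma$ has a connection form a residual set for the Whitney $C^\infty$ topology.
\end{prop}

\begin{proof}
We may restrict to the open and dense set of potentials with distinct critical values. A connection $\Gamma$ at a level in $\Sigma$ is then homoclinic to a separating saddle, and returns on the side from which it left. By Lemma \ref{branch} it coincides with its time reversal, so $v_\Gamma$ vanishes at some time.

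For each branch and each $n$, the condition that $v_\Gamma(t)\neq0$ for all $t\leq n$ is open. It suffices to show that it is dense. Suppose that $v_\Gamma(t_0)=0$. This is the only zero of $v_\Gamma$, since $\Gamma$ is not periodic. The point $x_0=x_\Gamma(t_0)$ lies on $\{W=\sigma\}$, so it is visited only at time $t_0$, and $\nabla W(x_0)\neq0$.

Let $\mathbf n$ be a unit vector orthogonal to $\nabla W(x_0)$, and let $\chi_1\geq0$ be a cut-off function equal to $1$ near $0$. For $\rho>0$ small, consider
$$W_\eta(x)=W(x)+\eta\,\chi_1\big((x-x_0)/\rho\big)\,(x-x_0)\cdot\mathbf n .$$
We have $x_\Gamma(t)-x_0=-\frac12(t-t_0)^2\nabla W(x_0)+O((t-t_0)^4)$. So the branch spends a time of order $\sqrt\rho$ in the support of the perturbation, and there the additional force is $-\eta(\chi_1\mathbf n+O(\rho))$. Hence
$$\partial_\eta v_\Gamma(t_0)\big|_{\eta=0}=-\mathbf n\int_{-\infty}^{t_0}\chi_1\big((x_\Gamma-x_0)/\rho\big)\D t+O(\rho^{3/2}),$$
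and the integral is at least $c\sqrt\rho$. For $\rho$ small, this vector is not parallel to $\partial_tv_\Gamma(t_0)=-\nabla W(x_0)$. The map $(t,\eta)\mapsto v_\Gamma$ is then an immersion at $(t_0,0)$, so this zero is isolated. For small $\eta\neq0$, the perturbed branch therefore has non zero velocity for all $t\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{double}]
Items a) and d) follow from Theorem \ref{main} and Proposition \ref{generic}. For a double well, each crossing changes the well. So $\cQ^{\delta,\theta}=\Theta_\delta(\theta)\cQ^{\mathrm E}$, with
$$\Theta_\delta(\theta)=1-\sum_\pm\PP_{\s,\pm}(\text{the number of crossings is odd}).$$
This function is continuous and positive by Proposition \ref{positive}. If a branch is homoclinic, a chain starting on its side makes exactly one crossing with positive probability, by \eqref{step} and \eqref{drift}. So $\Theta_\delta<1$, which proves b).

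For c), let $W_1$ be an even function on $\R$ satisfying Hypothesis \ref{hyp}. We take it with $W_1''(0)=-1$ and with exactly two other critical points, which are minima. Let $x_1(t)$ be its homoclinic orbit on the positive side. Take an even function $g\geq0$ in $C_c^\infty(\R\setminus\{0\})$ with $\int g(x_1(t))\D t=1$. Take also a smooth function $w$, constant near $\pm\infty$, with $w(x_2)=x_2^2$ near $0$ and $x_2w'(x_2)\geq0$. For $\omega,k>0$, set
$$W(x_1,x_2)=W_1(x_1)+\tfrac12\omega^2x_2^2+\tfrac12k\omega\,g(x_1)w(x_2).$$
Its critical points lie on the axis $x_2=0$, and it is a double well with $\nu=1$ and transverse frequency $\omega$. The two branches are homoclinic and lie on the axis. By symmetry they have the same action $A$ and the same matrix $S$. Moreover $A$ and $t_\Gamma$ do not depend on $\omega$ and $k$.

The transverse linearized equation is
$$\dot\zeta=-i\omega\zeta-ik\,g(x_1(t))\re\zeta .$$
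The function $g(x_1(t))$ has compact support. So as $\omega\to0$, the matrix $S$ tends to the shear $S_0z=z-ik\re z$. By the continuity established in the proof of Proposition \ref{positive}, $\Theta_\delta(\theta)$ tends to the value $\Theta^0(\theta)$ obtained with the matrix $S_0$ and the exponent $\omega/\nu=0$.

For this limit chain, $z_n=(\theta S_0)^nz_0$. The joint law of $z_0$ and $(E_n)$ does not depend on $k$ or $\theta$, and
$$\Theta^0(\theta)=1-2\,\PP\big(\#\{n\geq1\,;\,E_n>|z_n|^2\}\text{ is odd}\big).$$

For $\theta=1$ we have $z_n=z_0-ink\re z_0$. So $|z_n|\to\infty$ almost surely as $k\to\infty$, for each $n\geq1$. Together with \eqref{drift}, this gives $\Theta^0(1)\to1$.

Now take $\theta_k=\e^{i\phi}$ with $2\cos\phi+k\sin\phi=0$. The real matrix $\theta_kS_0$ has trace $0$ and determinant $1$, so its square is $-1$ and $z_2=-z_0$. The event
$$\{E_1<0,\quad E_2>|z_0|^2,\quad E_n<0\text{ for all }n\geq3\}$$
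has a probability $p_*>0$ independent of $k$, and on it there is exactly one crossing. Hence $\Theta^0(\theta_k)\leq1-2p_*$.

Fix $k$ so large that $\Theta^0(1)>1-p_*$, and then take $\omega$ small. We obtain $\Theta_\delta(1)>\Theta_\delta(\theta_k)$. For this potential $\kappa(h,\delta h)=\Theta_\delta(h^{i\omega})+o(1)$, and the leading term is a non constant periodic function of $\log h$.
\end{proof}

\end{document}
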